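\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Orb}{\operatorname{Orb}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\Avg}{\overline{\operatorname{Avg}}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}
\title[Height uniformity for almost all parameters]{Height uniformity and integral points in orbits for almost all parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

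\begin{abstract}
The height uniformity conjecture predicts that, in a family of curves over a number field, the logarithmic height of an $S$-integral point is at most linear in that of the parameter. We prove this bound outside a set of parameters of density zero, with a power saving, for every family over projective space of curves of any genus with at least three punctures. As an application, consider a non-isotrivial family of rational maps whose second iterate is not a polynomial. We show that there is an $N$ such that, for almost every map in the family, no infinite rational orbit contains an $S$-integer after the $N$th step. The proofs are unconditional and rest on a subspace theorem in which the number field varies.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field, let $S$ be a finite set of places that includes the archimedean ones, and let $\varphi\in K(z)$ have degree $d\geq2$. When $\varphi^2$ is not a polynomial, Silverman \cite{SilInt} showed that every orbit $\Orb_\varphi(x)=\{\varphi^n(x)\}_{n\geq0}$ in $\PP^1(K)$ meets $\OO_{K,S}$ in a finite set; see \cite{HS,Yap} for bounds on its size. Hindes \cite[Lemma 2.3]{Hindes} observed that for a fixed map there is a largest iterate that can produce an $S$-integer, valid for all wandering basepoints at once; see also \cite{GH}. For a one-parameter family of maps with one marked basepoint, he obtained such a largest iterate \cite[Theorem 1.4]{Hindes} by assuming a height uniformity conjecture \cite[Conjecture 3.1]{Hindes}.

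That conjecture concerns a family of curves $\CC_P$ equipped with functions $f_P$. It asserts that
\begin{equation}\label{conj}
h_{\CC}(x)\leq\kappa_1\,h(P)+\kappa_2\qquad\text{for all $x\in\CC_P(K)$ with $f_P(x)\in\OO_{K,S}$,}
\end{equation}
provided that $\CC_P$ has positive genus or $f_P$ has at least three poles. Bounds of this shape go back to conjectures of Hall and Lang, and Ih \cite{Ih1,Ih2} derived them in positive genus from Vojta's conjecture. Much less is known unconditionally. Linear forms in logarithms, where they apply, bound $h_\CC(x)$ by a power of $H(P)=e^{h(P)}$; see \cite{Pasten} for recent progress. The moving target theorems of Vojta \cite{Vojta} and Ru--Vojta \cite{RV} give bounds of the right shape, but they need the poles of all the $f_P$ to lie in one number field. In a typical family the poles generate a different field on almost every fiber.

In this paper, we prove \eqref{conj} for almost all fibers whenever there are three poles. Call a subset of $\PP^b(K)$ \emph{sparse} if, for some $\eta>0$, it contains a proportion $O(B^{-\eta})$ of the points with $H(P)\leq B$. Likewise, a subset of $\ZZ^r$ is sparse if it contains $O(B^{r-\eta})$ points of sup norm $|\tau|\leq B$.

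\begin{theorem}\label{thm:curves}
Let $U\subseteq\PP^b_K$ be a dense open set, and let $\CC\rightarrow U$ be a smooth projective family of geometrically connected curves of any genus, with a height function $h_\CC$. Let $f:\CC\rightarrow\PP^1$ be a morphism which is non-constant with at least three distinct poles on each geometric fiber. Then there are a constant $\kappa$ and a sparse set $\mathcal{E}$ such that
\[h_\CC(x)\leq\kappa\,h(P)\]
for all $P\in U(K)\smallsetminus\mathcal{E}$ and all $x\in\CC_P(K)$ with $f(x)\in\OO_{K,S}$. The same holds for a dense open set $U\subseteq\mathbb{A}^r_K$ and parameters in $\ZZ^r$.
\end{theorem}

Now let $\phi:\PP^b\dashrightarrow\Rat_d$ be a family of rational maps over $K$, which we also view as one map over $K(\PP^b)$. It is \emph{isotrivial} if it is conjugate over the algebraic closure of that field to a map with constant coefficients. Theorem \ref{thm:curves} leads to a largest iterate that is independent of the map and of the basepoint. In particular, the basepoint need not vary algebraically with the parameter.

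\begin{theorem}\label{thm:orbits}
Suppose that $d\geq2$, that $\phi$ is not isotrivial, and that $\phi^2\notin K(\PP^b)[z]$. Then there are an integer $N\geq4$ and a sparse set $\mathcal{E}\subseteq\PP^b(K)$ such that
\[\phi_P^n(x)\notin\OO_{K,S}\]
for all $P\notin\mathcal{E}$, all $\phi_P$-wandering points $x\in\PP^1(K)$, and all $n>N$.
\end{theorem}

The sparse set does not affect averages. Let $I_\phi$ be the set of $P\in\PP^b(K)$ for which $\phi_P\in\Rat_d$ is defined and $\phi_P^2$ is not a polynomial. Write $\Avg$ for the upper limit, as $B\rightarrow\infty$, of the mean over those $P\in I_\phi$ with $H(P)\leq B$.

\begin{corollary}\label{cor:avg}
In the setting of Theorem \ref{thm:orbits}, let $x$ range over all $\phi_P$-wandering points of $\PP^1(K)$. Then
\[\Avg\;\#\Big(\OO_{K,S}\cap\bigcup_x\{\phi_P^n(x)\}_{n>N}\Big)=0,\qquad
\Avg\;\max_x\#\big(\Orb_{\phi_P}(x)\cap\OO_{K,S}\big)\leq N+1.\]
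\end{corollary}

The second assertion is an averaged form of Silverman's uniformity conjecture \cite[Conjecture 3.47]{SilDyn}.

\begin{remark}
We do not prove the whole of \eqref{conj}. We cannot show that $\mathcal{E}$ is finite, and we do not treat curves of positive genus with only one or two poles. The usual reduction to three poles passes through twisted covers, which need not vary algebraically with $P$.
\end{remark}

We deduce Theorem \ref{thm:curves} from a subspace theorem that holds uniformly over almost all specializations of a function field (Theorem \ref{thm:subspace}). Roth's method compares $m$ large solutions by means of an auxiliary polynomial. If they lie in $m$ independent fields of degree $g$, the number of conditions on the polynomial is multiplied by $g^m$, and the method fails. However, a set of parameters that is not sparse has many points on a short progression $t+su$, where $u$ is small relative to $t$ at every place of $S$. We impose the vanishing conditions only to high order at $u=0$, where the $m$ fields coincide. This is a Pad\'e condition of the kind used for $G$-functions \cite{Bombieri}. Its cost is polynomial in $m$, whereas the law of large numbers saves a factor exponential in $m$. Since $t$, $u$ and $s$ remain variables, the polynomial has small height, and Faltings' product theorem applies to it.

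Section \ref{s:orbits} deduces the dynamical results from Theorem \ref{thm:curves}. Section \ref{s:curves} deduces that theorem from Theorem \ref{thm:subspace}, which is proved in Sections \ref{s:subspace} and \ref{s:gap}.

\section{Integral points in all orbits of a family}\label{s:orbits}

Heights are absolute throughout. Put $r=(b+1)[K:\QQ]$ and identify $\OO_K^{b+1}$ with $\ZZ^r$. Each $P\in\PP^b(K)$ has a vector of homogeneous coordinates $\tau\in\ZZ^r$ with $|\tau|\ll H(P)$, and by Schanuel's theorem there are $\asymp B^r$ points with $H(P)\leq B$. In particular, a hypersurface of bounded degree contains a proportion $O(B^{-1})$ of these points, uniformly in its coefficients. We also use the estimate \cite[Theorem 3.1]{CS}
\begin{equation}\label{CS}
|\hat h_{\phi_P}(x)-h(x)|\ll h(P)+1.
\end{equation}

\begin{proof}[(Proof of Theorem \ref{thm:orbits})]
By \cite[Proposition 3.44]{SilDyn}, the map $\phi^4$ has at least three poles. Apply Theorem \ref{thm:curves} to $\CC=U\times\PP^1$ and $f=\phi^4$, for a suitable $U$. Suppose that $x$ is wandering and that $\phi_P^n(x)\in\OO_{K,S}$ with $n\geq4$. For $P$ outside a sparse set we get $h(\phi_P^{n-4}(x))\leq\kappa h(P)$, so that $d^{n-4}\hat h_{\phi_P}(x)\ll h(P)$ by \eqref{CS}. The following lemma now bounds $n$.
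\end{proof}

\begin{lemma}\label{lem:small}
If $\phi$ is not isotrivial, there is a $c>0$ such that $\hat h_{\phi_P}(x)\geq c\,h(P)$ for all $P$ outside a sparse set and all wandering $x\in\PP^1(K)$.
\end{lemma}

\begin{proof}[(Proof of Lemma \ref{lem:small})]
We first work over $\Kb(\PP^b)$, with its usual height. A point $z$ of $\PP^1$ of degree $e_2$ over this field is cut out by an irreducible form on $\PP^b\times\PP^1$ of some bidegree $(e_1,e_2)$, and $h(z)=e_1/e_2$. We claim that, given $e$, the following holds for all large $n$:
\begin{equation}\label{ff}
\deg z\leq e,\quad h(z)\leq e,\quad h(\phi^n(z))\leq e\quad\Longrightarrow\quad z\text{ is preperiodic.}
\end{equation}
Since $\hat h_\phi-h$ is bounded, the hypotheses give $h(\phi^j(z))\leq e'$ for all $j\leq n$, with $e'$ independent of $n$. Fix one of the finitely many possible bidegrees, and let $Z$ run over the projective space of all forms of that bidegree. The push-forward by $\phi^j$ of the zero-cycle of $Z$ is defined by a resultant. This is a non-zero binary form whose coefficients are forms on $\PP^b$ of fixed degree, depending polynomially on $Z$. The height of the push-forward is that degree minus the degree of the greatest common divisor of the coefficients. Hence it is a closed condition on $Z$ that this height be at most $e_2e'$. By noetherianity, finitely many of these conditions imply all of them. So $\hat h_\phi(z)=0$ if $n$ is large, and \eqref{ff} follows from \cite[Corollary 1.8]{Baker}.

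We now apply Broberg's theorem \cite{Broberg} twice, in the manner of \cite{ELV}. As stated in \cite[\S2]{ELV}, it has the following consequence. Given $C$ and an ambient projective space, there is an $e$ such that, for every irreducible subvariety $V$ over $K$ of positive dimension and degree at least $e$, the points of $V(K)$ with $H\leq B^C$ lie on $O(B^{1/4})$ divisors of $V$ of bounded degree. The bounds depend on $V$ only through its degree.

Let $X\subseteq\PP^b\times\PP^1\times\PP^1$ be the closure of the set of triples $(P,x,\phi_P^n(x))$, in the Segre embedding. If $H(P)\leq B$ and $\hat h_{\phi_P}(x)\leq d^{-n}h(P)$, then by \eqref{CS} the triple has $H\leq B^C$, with $C$ independent of $n$. Choose $e$ for this $C$, and then choose $n$ so that \eqref{ff} holds and $d^n\geq e$. Since $\deg X\geq d^n$, our triples lie on $O(B^{1/4})$ geometrically irreducible varieties $V\subset X$ of dimension $b$ and bounded degree.

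If $V$ is not defined over $K$, its $K$-points lie in its intersection with a conjugate. Suppose that $V$ is defined over $K$ and dominates $\PP^b$. Then it corresponds to a point $z$ as above, and
\[\deg V\geq(\deg z)\big(1+h(z)+h(\phi^n(z))\big).\]
If $z$ is preperiodic, then so is $x$ for every triple on $V$. Otherwise $\deg V>e$ by \eqref{ff}, and Broberg's theorem applies to $V$. Altogether, the parameters $P$ admitting a wandering $x$ with $\hat h_{\phi_P}(x)\leq d^{-n}h(P)$ lie on $O(B^{1/2})$ hypersurfaces of bounded degree. They form a proportion $O(B^{-1/2})$.
\end{proof}

\begin{proof}[(Proof of Corollary \ref{cor:avg})]
Let $P\in I_\phi$ with $H(P)\leq B$. Choose three distinct poles of $\phi_P^4$. They have logarithmic height $O(\log B)$ and lie in a field $E$ of bounded degree. Let $S'$ consist of the places of $E$ above $S$, those of bad reduction for $\phi_P$, and those at which two of the three poles are congruent. Then $\#S'\ll\log B/\log\log B$.

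Let $\mu$ be the M\"obius transformation taking the three poles to $0,1,\infty$. If $\phi_P^4(x)\in\OO_{K,S}$, then $\mu(x)$ and $1-\mu(x)$ are $S'$-units. By \cite{Ev84}, there are at most $3\cdot7^{[E:\QQ]+2\#S'}=B^{o(1)}$ such $x$. Thus the first quantity in the corollary is always at most $B^{o(1)}$, and it vanishes outside a sparse set. So its average is zero. The second quantity exceeds the first by at most $N+1$.
\end{proof}

\section{Height uniformity in families of curves}\label{s:curves}

For a place $w$ of a number field $E$, let $|\cdot|_w$ extend the standard absolute value on $\QQ$, and put $\omega_w=[E_w:\QQ_w]/[E:\QQ]$. A \emph{frame} is a basis $L_1,\dots,L_n$ of the linear forms on $K^n$, together with real weights $c_1,\dots,c_n$ of sum zero. Let $\FF$ be a finite set of frames. An \emph{$\FF$-system} on $E\supseteq K$ assigns a frame in $\FF$ to each place $w\mid S$ of $E$. At all other places we use the coordinate forms with zero weights. Places of extensions of $E$ inherit the frames below them. For $Q\geq1$ and $\mathbf{x}\in\Kb^n$, the \emph{twisted height} is
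\[H_Q(\mathbf{x})=\prod_w\|\mathbf{x}\|_{w,Q}^{\omega_w},\qquad\|\mathbf{x}\|_{w,Q}=\max_j|L_{w,j}(\mathbf{x})|_w\,Q^{-c_{w,j}},\]
computed over any finite extension of $E$ containing the coordinates of $\mathbf{x}$.

Let $t=(t_1,\dots,t_r)$, and let $\Phi\in\OO_K[t,Y]$ be absolutely irreducible and monic of degree $g$ in $Y$. Call $\tau\in\ZZ^r$ \emph{regular} if $\Phi(\tau,Y)$ is irreducible over $K$. In that case, let $F_\tau=K(\theta_\tau)$ be the field generated by a root.

\begin{theorem}\label{thm:subspace}
Given $\Phi$, $S$, $\FF$ and $\eps>0$, there are a constant $C$, a sparse set $\mathcal{E}\subseteq\ZZ^r$, and finitely many non-zero linear forms over $K$ with the following property. Every $\tau\notin\mathcal{E}$ is regular, and for every $\FF$-system on $F_\tau$ and every $Q\geq|\tau|^C$, each $\mathbf{x}\in\Kb^n$ with $H_Q(\mathbf{x})\leq Q^{-\eps}$ is a zero of one of these forms.
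\end{theorem}

To apply it, we combine the proof of Siegel's theorem due to Corvaja and Zannier \cite{CZ} with Steinmetz's device for making moving coefficients constant \cite{Steinmetz,RV}.

\begin{proof}[(Proof of Theorem \ref{thm:curves})]
The identification $\ZZ^r=\OO_K^{b+1}$ of Section \ref{s:orbits} defines a dominant map $\mathbb{A}^r_K\dashrightarrow\PP^b_K$. Pulling back along it, we see that it suffices to treat parameters $\tau\in\ZZ^r$. Since $\CC\rightarrow U\times\PP^1$ is finite, it suffices to show that $h(f(x))\ll\log|\tau|$.

Let $\Gamma$ be the generic fiber. Choose a finite extension $F/K(t)$ over which all the poles $\mathfrak{p}_1,\dots,\mathfrak{p}_\nu$ of $f$ on $\Gamma$ are rational. After enlarging $K$ we may assume that it is algebraically closed in $F$. Then $F=K(t,\theta)$, where $\theta$ is a root of a polynomial $\Phi$ as above. We evaluate elements of $F(\Gamma)$ at $x\in\CC_\tau(K)$ by specializing $(t,\theta)$ to $(\tau,\theta_\tau)$.

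A proper closed subset of $\CC$ is finite over a dense open subset of $U$, and its points there satisfy the required bound. So we may assume that any finitely many prescribed non-zero elements of $F(\Gamma)$ are defined and non-zero at $x$. Put $B=|\tau|$, $Q=H(f(x))$ and $M_w=\max\{1,|f(x)|_w\}$, and assume that $Q\geq B\geq2$. Note that $Q=\prod_{w\mid S}M_w^{\omega_w}$, because $f(x)$ is an $S$-integer.

Let $V$ be the Riemann--Roch space of $e(\mathfrak{p}_1+\dots+\mathfrak{p}_\nu)$ over $F$. As $\nu\geq3$, we may fix $e$ such that $\ell=\dim V>2e+1$. Elements of $V$ are integral over $F[f]$, so after scaling $V$ has a basis $\psi_1,\dots,\psi_\ell$ that is integral over $\OO_K[t,f]$. The values $\psi_j(x)$ are then integral outside $S$, and for some constant $k'$
\begin{equation}\label{psi}
|\psi_j(x)|_w\leq B^{O(1)}M_w^{k'}.
\end{equation}
For each $i$, choose a basis $\psi_{i1},\dots,\psi_{i\ell}$ of $V$ with distinct orders at $\mathfrak{p}_i$, scaled so that it lies in $\sum_j\OO_K[t,\theta]\psi_j$. The product $\Psi_i=\prod_j\psi_{ij}$ has order at least $\ell(\ell-1)/2-e\ell>0$ at $\mathfrak{p}_i$. Therefore, with $k=\deg f$, the functions $\chi_i=f\Psi_i^k$ have no common pole. It follows that the $\chi_i^{-1}$ generate the unit ideal of $F[\chi_1^{-1},\dots,\chi_\nu^{-1}]$. Evaluating an identity expressing this at $x$ gives $\min_i|\chi_i(x)|_w\leq B^{O(1)}$. Using \eqref{psi} when $M_w=1$, we find for each place $w\mid S$ of $F_\tau$ an index $i=i(w)$ with
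\begin{equation}\label{Psi}
|\Psi_i(x)|_w\leq B^{O(1)}M_w^{-1/k}.
\end{equation}

Let $\mathcal{B}_a$ be the set of monomials $t^\alpha\theta^j$ with $|\alpha|\leq a$ and $j<g$. Let $W$ be the $K$-vector space with basis $\{\beta\psi_j:\beta\in\mathcal{B}_a,\ j\leq\ell\}$, put $n=\dim W$, and let $\mathbf{x}\in F_\tau^n$ be the vector of values of this basis at $x$. Each element of $W$ defines a linear form in $\mathbf{x}$ with coefficients in $K$. There is an $a_0$, independent of $a$, such that $\beta\psi_{ij}\in W$ for all $\beta\in\mathcal{B}_{a-a_0}$. For fixed $i$ these elements are linearly independent over $K$. Complete them to a basis $L_{i1},\dots,L_{in}$ of $W$ with members of the original basis. For $i=i(w)$, the bounds \eqref{psi} and \eqref{Psi} give
\[\prod_{j=1}^n|L_{ij}(\mathbf{x})|_w\leq B^{O(1)}M_w^{-\#\mathcal{B}_{a-a_0}/k\,+\,k'\ell(\#\mathcal{B}_a-\#\mathcal{B}_{a-a_0})}\leq B^{O(1)}M_w^{-1},\]
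once $a$ is fixed and large, because $\#\mathcal{B}_{a-a_0}/\#\mathcal{B}_a\rightarrow1$.

Define weights at $w$ by $|L_{ij}(\mathbf{x})|_w=Q^{c_{w,j}}\prod_l|L_{il}(\mathbf{x})|_w^{1/n}$. They have sum zero. They are bounded, since the $L_{ij}(\mathbf{x})$ are non-zero numbers of bounded degree and of height $O(\log Q)$. Round them, with error at most $1/(4n\#S)$, to a fixed finite set of tuples of sum zero. This gives an $\FF$-system on $F_\tau$, with $\FF$ independent of $\tau$ and $x$, for which
\[H_Q(\mathbf{x})\leq B^{O(1)}Q^{-1/n+1/(4n)}.\]
The right side is at most $Q^{-1/(2n)}$ once $Q$ exceeds a fixed power of $B$. By Theorem \ref{thm:subspace}, for $\tau$ outside a sparse set, either $Q\leq B^{O(1)}$ or one of finitely many fixed non-zero elements of $W$ vanishes at $x$. The required bound holds in both cases.
\end{proof}

\section{The subspace theorem in families of number fields}\label{s:subspace}

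In this section, we reduce Theorem \ref{thm:subspace} to a statement about hyperplanes, following Schmidt \cite{Schmidt} and Evertse--Ferretti \cite{EF}. The height of a hyperplane is that of a linear form defining it. Given $S$, $\FF$, $\eps$, $C$ and $B$, call a regular $\tau$ with $|\tau|\leq B$ \emph{exceptional} if there are an $\FF$-system on $F_\tau$, a number $Q\geq B^C$, and a hyperplane $\Pi\subset\Kb^n$ such that:
\begin{enumerate}
\item[(i)] $\Pi$ is defined over $F_\tau$ but not over $K$;
\item[(ii)] $H(\Pi)\geq Q^\eps$;
\item[(iii)] $\Pi$ is spanned by vectors with $H_Q\leq Q^{-\eps}$.
\end{enumerate}

\begin{proposition}\label{prop:gap}
Given $\Phi$, $S$, $\FF$ and $\eps>0$, there are $C,\eta>0$ such that, for all large $B$, at most $B^{r-\eta}$ points are exceptional.
\end{proposition}

This is proved in the next section. For the reduction we need some facts about a system on a field $E$. The \emph{weight} of a subspace $T\subseteq\Kb^n$ is
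\[\wt(T)=\sum_{w\mid S}\omega_w\min_I\sum_{j\in I}c_{w,j},\]
where $I$ runs over the sets for which $(L_{w,j}|_T)_{j\in I}$ is a basis of $T^*$. The system is \emph{semistable} \cite{FW} if $\wt(T)\leq0$ for all $T$. Let $\lambda_1\leq\dots\leq\lambda_n$ be the successive infima of $H_Q$ on $\Kb^n$; clearly $Q^{-O(1)}\leq\lambda_i\leq Q^{O(1)}$ for $Q\geq2$.
\begin{enumerate}
\item[(a)] For a fixed semistable system, $\lambda_1\geq Q^{-o(1)}$ as $Q\rightarrow\infty$ \cite[Theorem 2.3]{EF}.
\item[(b)] One has $\lambda_1\cdots\lambda_n\asymp1$ \cite[\S9]{EF}.
\item[(c)] (Davenport's lemma \cite[\S\S9, 11]{EF}.) Let $w_0\nmid S$ be a place of $E$. There are a permutation $\pi$ and a basis $\mathbf{h}_1,\dots,\mathbf{h}_n$ of $\Kb^n$ such that $\|\mathbf{h}_i\|_{w,Q}\ll1$ for $w\mid S$, such that
\[|h_{i,\pi(j)}|_w\ll\min\{\lambda_i,\lambda_j\}^{1/\omega_{w_0}}\qquad\text{for }w\mid w_0,\]
and such that $\|\mathbf{h}_i\|_{w,Q}\leq1$ at all other places. Whenever $\lambda_k<\lambda_{k+1}$, the span of $\mathbf{h}_1,\dots,\mathbf{h}_k$ is defined over $E$.
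\end{enumerate}
The constants in (b) and (c) depend only on $S$, $\FF$ and $[E:\QQ]$.

\begin{proof}[(Proof of Theorem \ref{thm:subspace})]
The points that are not regular form a sparse set, by Cohen's form of Hilbert's irreducibility theorem \cite[\S\S3.2, 3.4]{Serre}. By a dyadic decomposition we may assume that $B/2<|\tau|\leq B$, with $B$ large.

The \emph{distribution} of a system records, for each $v\in S$ and each frame, the sum of $\omega_w$ over the places $w\mid v$ carrying that frame. Only finitely many distributions occur on the fields $F_\tau$. The distribution determines $\wt$, and it determines $H_Q$ on vectors with coordinates in $K$.

First we reduce to semistable systems, as in \cite[\S\S15--18]{EF}. Among the proper subspaces maximizing $\wt(T)/(n-\dim T)$ there is a unique one of least dimension, say $T_0$. The maximum $\mu$ is at least $0$. The space $T_0$ depends only on the distribution, and it is defined over $K$ because $\wt$ is Galois invariant. At $w\mid S$, let $I$ attain the minimum in $\wt(T_0)$. The forms vanishing on $T_0$ have a basis obtained by adding to each $L_{w,j}$ with $j\notin I$ a combination of the $L_{w,l}$ with $l\in I$ and $c_{w,l}\leq c_{w,j}$. Give these forms the weights $c_{w,j}$, shifted to have sum zero. The resulting system on $\Kb^n/T_0$ is semistable, since $T/T_0$ has weight $\wt(T)-(n-\dim T)\mu$. The image of $\mathbf{x}$ has twisted height $\ll Q^{-\mu}H_Q(\mathbf{x})$. Since only finitely many spaces $T_0$ occur, it suffices to show that $\lambda_1>Q^{-\eps}$ for semistable systems, for each $\eps>0$ and $\tau$ outside a sparse set. This is clear if $n=1$.

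Suppose then that a semistable system on $F_\tau$ has $\lambda_1\leq Q^{-\eps}$ with $Q\geq B^C$. We show that $\tau$ is exceptional for one of finitely many fixed choices of $(S',\FF',\eps')$. Proposition \ref{prop:gap} then completes the proof.

By (b) there is a $k$ with $\rho:=\lambda_k/\lambda_{k+1}\ll Q^{-\eps/n}$. Fix a place $v_0\notin S$ of $K$, and apply (c) with some $w_0\mid v_0$. Let $T$ be the span of $\mathbf{h}_1,\dots,\mathbf{h}_k$, and let $\mathbf{p}$ be a multiple of $\mathbf{h}_1\wedge\dots\wedge\mathbf{h}_k$ with coordinates in $F_\tau$. Exterior powers carry the systems obtained by wedging the forms and adding the weights. By (b) and (c),
\begin{equation}\label{plucker}
H_Q(\mathbf{p})\ll\lambda_1\cdots\lambda_k\ll\rho^{1/2}.
\end{equation}
Liouville's inequality, applied to the forms attaining the minima in $\wt(T)$, gives $H_Q(\mathbf{p})\gg H(\mathbf{p})^{-O(1)}Q^{-\wt(T)}$. As $\wt(T)\leq0$, we get $H(\mathbf{p})\geq Q^{\eps'}$ for a fixed $\eps'>0$.

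Next, $T$ is not defined over $K$. Otherwise we could compute $H_Q(\mathbf{p})$ in one system with the same distribution, chosen in advance. By (a) and (b), all successive infima of that system are $Q^{o(1)}$. Wedging $\mathbf{p}$ with $n-k$ suitable vectors of twisted height $Q^{o(1)}$ gives a non-zero element of $\bigwedge^n\Kb^n$, whose twisted height is $\asymp1$. So $H_Q(\mathbf{p})\geq Q^{-o(1)}$, contrary to \eqref{plucker}.

The hyperplane $\Pi=\{\xi:\xi\wedge\mathbf{p}=0\}$ of $\bigwedge^{n-k}\Kb^n$ therefore satisfies (i) and (ii). It is spanned by the products $\mathbf{h}_I=\bigwedge_{i\in I}\mathbf{h}_i$ with $\#I=n-k$ and $I\neq I_0:=\{k+1,\dots,n\}$. Put $\lambda'_J=\prod_{j\in J}\lambda_j$ for $J\neq I_0$, and $\lambda'_{I_0}=\rho\prod_{j\in I_0}\lambda_j$. By (c), for $I\neq I_0$ the $\pi(J)$-coordinate of $\mathbf{h}_I$ is $\ll(\lambda'_J)^{1/\omega_{w_0}}$ at the places above $w_0$. By (b), the geometric mean $\lambda'$ of the $\lambda'_J$ is $\asymp\rho^{1/\binom{n}{k}}$. At $w_0$, give the $\pi(J)$-coordinate the weight $c_J$ defined by $Q^{c_J}=(\lambda'_J/\lambda')^{1/\omega_{w_0}}$. These weights are bounded and have sum zero, and in the new system $H_Q(\mathbf{h}_I)\ll\lambda'$. After rounding the weights to a fine enough finite set and decreasing $\eps'$, we obtain (iii) with $S'=S\cup\{v_0\}$.
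\end{proof}

\section{A gap principle along arithmetic progressions}\label{s:gap}

It remains to prove Proposition \ref{prop:gap}. Implied constants depend only on $K,\Phi,S,\FF,\eps$, unless a subscript $m$ is shown. We choose further constants in the order $C_1$, $A$, $m$, and then $\eta$ and $C$. Constants with subscript $m$ may also depend on $C_1$ and $A$. Finally, $B$ is taken large. Let $c\geq1$ bound the absolute values of the weights in $\FF$, assume that $\eps\leq1$, and put
\[\delta=\frac{1}{8r(\#S+1)},\qquad\eps_1=\frac{\eps}{10c\,\#S},\qquad R=\lfloor B^{2\eta}\rfloor,\qquad\eta\leq\frac{\delta}{10}.\]
For each exceptional point, we fix a system, a number $Q$ and a hyperplane $\Pi$ as in the definition.

Let $\Delta(t)$ be the discriminant of $\Phi$, and let $\theta_1,\dots,\theta_g$ be its roots in an algebraic closure of $K(t)$. The implicit function theorem, in Eisenstein's form, gives
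\begin{equation}\label{eis}
\theta_a\big(t+\Delta(t)^2z\big)=\sum_\alpha b_\alpha\big(t,\theta_a(t)\big)z^\alpha,\qquad b_\alpha\in\OO_K[t,Y],
\end{equation}
where the degree of $b_\alpha$ and the logarithmic sizes of its coefficients are $O(|\alpha|+1)$.

Let $q$ be the product, over the primes $p$ below $S$, of the least power of $p$ that is at least $B^\delta$. We consider progressions $t_0+su_0$, $1\leq s\leq R$, with
\begin{equation}\label{pairs}
t_0\in\ZZ^r,\quad|t_0|\leq2B,\qquad u_0\in q\ZZ^r,\quad|u_0|\leq B^{1-\delta}.
\end{equation}
Call $t_0$ \emph{admissible} if $|\Delta(t_0)|_v\geq B^{\deg\Delta-\delta/5}$ for archimedean $v$ and $|\Delta(t_0)|_v\geq B^{-\delta/5}$ for finite $v\in S$. Let $\mathcal{D}_v\subset\mathbb{C}_v^r$ be the polydisc about $t_0$ of radius $B^{1-\delta/2}$ in the first case and $B^{-\delta/2}$ in the second. For admissible $t_0$, the roots of $\Phi$ are analytic on $\mathcal{D}_v$ and bounded there by $B^{O(1)}$. Indeed, $\Delta$ has no zero on $\mathcal{D}_v$ in the first case, and \eqref{eis} converges in the second.

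For each $v\in S$, fix a $K[t]$-embedding of $K[t,\theta_1,\dots,\theta_g]$ into the analytic functions on $\mathcal{D}_v$. Every term $\tau$ of the progression lies in $\mathcal{D}_v$. If $\tau$ is regular, the $K$-embeddings $F_\tau\rightarrow\mathbb{C}_v$ are given by $\theta_\tau\mapsto\theta_a(\tau)$. So a system on $F_\tau$ attaches a frame to each pair $(v,a)$. We call this map $S\times\{1,\dots,g\}\rightarrow\FF$ its \emph{type}. There are finitely many types.

We now construct the auxiliary polynomial. Let $y=(t,u,s_1,\dots,s_m)$ be $2r+m$ variables, and let $X_1,\dots,X_m$ be blocks of $n$ variables. Given positive integers $D,d_1,\dots,d_m$, put $\sigma=AmD$ and $D'=m\sigma$. Consider polynomials
\[G=\sum_{0\leq e_1,\dots,e_m<g}G_e(y;X_1,\dots,X_m)\,Y_1^{e_1}\cdots Y_m^{e_m}\]
of total degree at most $D$ in $(t,u)$, of degree at most $D'$ in each $s_i$, and homogeneous of degree $d_i$ in $X_i$. For $\mathbf{a}\in\{1,\dots,g\}^m$, let $G^{\mathbf{a}}$ be the result of substituting $Y_i=\theta_{a_i}(t+s_iu)$.

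Fix a type. For $v\in S$, let $(L_{ij},c_{ij})_j$ be the frame attached to $(v,a_i)$, and write $G^{\mathbf{a}}$ as a polynomial in the forms $L_{ij}(X_i)$. Call the monomial $\prod L_{ij}(X_i)^{k_{ij}}$ \emph{heavy} if
\[\sum_{i,j}\frac{k_{ij}c_{ij}}{d_i}>\frac{\eps m}{10\,\#S}.\]

\begin{lemma}\label{lem:aux}
Let $A$ be a positive integer, and let $m$ be large in terms of $A$. For every type and all $D,d_1,\dots,d_m$, there is a non-zero $G$ with integer coefficients of size $\exp O_m(D+\sum d_i)$ such that, for all $v$ and $\mathbf{a}$, the coefficient of every heavy monomial in $G^{\mathbf{a}}$ vanishes to order at least $\sigma$ along $u=0$.
\end{lemma}

\begin{proof}[(Proof of Lemma \ref{lem:aux})]
Let $N_X$ be the number of monomials of multidegree $(d_1,\dots,d_m)$. For a uniformly random monomial, the $m$ sums $\sum_jk_{ij}c_{ij}/d_i$ are independent, have mean zero, and lie in $[-c,c]$. By Hoeffding's inequality, at most $e^{-c_0m}N_X$ monomials are heavy, with $c_0>0$ independent of $m$.

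Fix $v$, $\mathbf{a}$ and a heavy monomial. We must annihilate at most $\sigma^r$ Taylor coefficients in $u$. By \eqref{eis}, each of them, multiplied by $\Delta^{2\sigma}$, is a combination of the $g^g$ monomials in $\theta_1(t),\dots,\theta_g(t)$ with exponents less than $g$. The coefficients of this combination are polynomials of degree $O(\sigma)$ in $t$ and less than $D'+\sigma$ in each $s_i$. We require these polynomials to vanish. Since $(D'+\sigma)^m\leq3D'^m$, the total number of linear equations over $K$ is
\[\ll g^m\,e^{-c_0m}N_X\,\sigma^{2r}D'^m.\]
The number of unknowns is $\gg g^mN_XD^{2r}D'^m$. The ratio is $\ll(Am)^{2r}e^{-c_0m}$, which is less than $1/(2[K:\QQ])$ for large $m$. After clearing denominators, the equations have coefficients in $\OO_K$ of size $\exp O_m(D+\sum d_i)$. Siegel's lemma gives the result.
\end{proof}

Fix a progression \eqref{pairs} with $t_0$ admissible. Let $\tau_i=t_0+s_i^0u_0$, for $1\leq i\leq m$, be exceptional terms of the same type, not necessarily distinct, with data $(Q_i,\Pi_i)$. Put $y_0=(t_0,u_0,s_1^0,\dots,s_m^0)$. Suppose that, for some real number $\Theta$,
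\begin{equation}\label{scale}
(1-\eps_1)\Theta\leq d_i\log Q_i\leq\Theta\quad(1\leq i\leq m),\qquad D=\Big\lfloor\frac{\Theta}{C_1\log B}\Big\rfloor.
\end{equation}
We take $C\geq mC_1$, so that $D\geq m$. Let $G$ be given by Lemma \ref{lem:aux}.

Choose any $K$-embeddings $F_{\tau_i}\rightarrow\Kb$, and use them to transport the systems and the hyperplanes. The $i$th embedding selects a root of $\Phi(t+s_iu,Y_i)$ in $\Kb[[y-y_0]]$. Substituting these roots in $G$ gives a series $\widehat G\in\Kb[[y-y_0]][X_1,\dots,X_m]$. Let $\xi_{i1},\dots,\xi_{i,n-1}$ be a basis of $\Pi_i$ as in (iii), let $\xi_{in}$ be a standard basis vector outside $\Pi_i$, and write $X_i=\sum_jZ_{ij}\xi_{ij}$.

\begin{lemma}\label{lem:vanish}
The constants $C_1,A,m,\eta$ can be chosen so that, for large $B$, the coefficient of $(y-y_0)^\alpha\prod Z_{ij}^{J_{ij}}$ in $\widehat G$ is zero whenever $|\alpha|\leq2D$ and $\sum_iJ_{in}/d_i\leq1$.
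\end{lemma}

\begin{proof}[(Proof of Lemma \ref{lem:vanish})]
Call the coefficient $\gamma$. We work in a number field containing all the data, and put $\ell_w=\sum_{i,j}J_{ij}\log\|\xi_{ij}\|_{w,Q_i}$. For $w\nmid S$, \eqref{eis} gives
\begin{equation}\label{outside}
\log|\gamma|_w\leq\ell_w-4D\sum_i\log|\Delta(\tau_i)|_w.
\end{equation}

Now let $w$ lie above $v\in S$. Under a corresponding embedding in $\mathbb{C}_v$, the series $\widehat G$ is the expansion of some $G^{\mathbf{a}}$, and the frame of the $i$th system at $w$ is the one attached to $(v,a_i)$. Let $y$ range over the polydisc about $y_0$ of radius $1$ if $v$ is archimedean, and of radius $B^{-\delta}$ otherwise. For a scalar $z$ with $|z|_v\leq B^{\delta/4}$, all the points $t+zs_iu$ lie in $\mathcal{D}_v$. Hence the coefficients of $G^{\mathbf{a}}$, as a polynomial in the $L_{ij}(X_i)$, are bounded at $(t,zu,s)$ by $e^\Omega$, where
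\[\Omega=O(mD\log B)+mD'\log(R+1)+O_m\Big(D+\sum d_i\Big).\]
By the Schwarz lemma in $z$, the heavy coefficients are bounded at $z=1$ by $e^\Omega B^{-\delta\sigma/4}$.

The coefficient of $\prod Z_{ij}^{J_{ij}}$ in a monomial $\prod L_{ij}(X_i)^{k_{ij}}$ has absolute value at most
\[n^{\sum d_i}\,e^{\ell_w}\prod_iQ_i^{\sum_jk_{ij}c_{ij}}.\]
If the monomial is not heavy, then by \eqref{scale} the last product is at most $\exp(\eps m\Theta/(5\#S))$. If it is heavy, the product is at most $e^{cm\Theta}$, and this is at most $B^{\delta\sigma/4}$ provided that $A\geq8cC_1/\delta$. Cauchy's inequality in $y$ costs a factor of at most $B^{2\delta D}$. After enlarging the implied constants in $\Omega$, we obtain
\begin{equation}\label{inside}
\log|\gamma|_w\leq\ell_w+\Omega+\frac{\eps m\Theta}{5\,\#S}.
\end{equation}

We have $H_{Q_i}(\xi_{ij})\leq Q_i^{-\eps}$ for $j<n$, and $H_{Q_i}(\xi_{in})\leq Q_i^{O(1)}$. Therefore $\sum_w\omega_w\ell_w\leq-\frac{9}{10}\eps m\Theta+O(\Theta)$. Summing \eqref{outside} and \eqref{inside} gives
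\[\sum_w\omega_w\log|\gamma|_w\leq-\tfrac{7}{10}\eps m\Theta+O\Big(\frac{m\Theta}{C_1}\Big)+O(\Theta)+O(Am^3\eta\,\Theta)+O_m\Big(\frac{\Theta}{\log B}\Big).\]
We make each error term at most $\eps m\Theta/10$ in turn: choose $C_1$, then $A$ as above, then $m$ (also large enough for Lemma \ref{lem:aux}), then $\eta$, and finally take $B$ large. The sum is then negative, so $\gamma=0$ by the product formula.
\end{proof}

The constants $C_1$, $A$ and $m$ are now fixed; we remain free to decrease $\eta$ and increase $C$. We play Lemma \ref{lem:vanish} against two zero estimates, according as the $\log Q_i$ are far apart or close together.

The first uses Faltings' product theorem \cite{Faltings}, in the explicit form of the Corollary to Theorems 1 and 2 of \cite{Ev95}. Given $n_0,\dots,n_m$ and $\vartheta>0$, there is a $\Lambda\geq1$ with the following property. Let $\mathcal{G}\neq0$ be a form over $K$ on $\prod\PP^{n_i}$ of multidegree $(e_0,\dots,e_m)$, where $e_i\geq\Lambda e_{i+1}$. Suppose that $\mathcal{G}$ has index at least $\vartheta$ at a point $(p_0,\dots,p_m)$, a derivative in the $i$th factor having weight $1/e_i$. Then some $p_i$ lies on a proper irreducible subvariety $V\subset\PP^{n_i}$ of degree at most $\Lambda$, defined over an extension of $K$ of degree at most $\Lambda$, with
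\begin{equation}\label{product}
e_i\,h(V)\leq\Lambda\big(e_0+h(\mathcal{G})\big).
\end{equation}

\begin{lemma}\label{lem:far}
There are a constant $\Lambda$ and a non-zero polynomial $\Xi(y)$, independent of $\eta$, $C$ and $B$, with the following property for large $C$ and $B$. If $\tau_1,\dots,\tau_m$ are as above and $\log Q_{i+1}\geq2\Lambda\log Q_i$ for all $i<m$, then $\Xi(y_0)=0$.
\end{lemma}

\begin{proof}[(Proof of Lemma \ref{lem:far})]
Take $\Theta$ large and $d_i=\lfloor\Theta/\log Q_i\rfloor$. Then \eqref{scale} holds, $d_i\geq\Lambda d_{i+1}$, and $D/d_1\geq C/(2C_1)$. The algebra obtained from $K(y)$ by adjoining $Y_1,\dots,Y_m$ with $\Phi(t+s_iu,Y_i)=0$ is a product of fields. Choose a factor in which $G$ is non-zero, of degree $e\leq g^m$ say, and let $\mathcal{G}\in K[y,X_1,\dots,X_m]$ be the norm of $G$ from that factor. It has degree $O_m(D)$ in $y$, degree $ed_i$ in $X_i$, and height $O_m(D)$.

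Since $\Delta(\tau_i)\neq0$, the expansion of $\mathcal{G}$ at $y_0$ is a product of $e$ series $\widehat G$, for various choices of embeddings. Give the variables $y-y_0$ weight $1/(2D)$, and give a linear form defining $\Pi_i$ weight $1/d_i$, where the $\Pi_i$ correspond to one of these choices. By Lemma \ref{lem:vanish}, the polynomial $\mathcal{G}$ vanishes to weighted order at least $1$ along $\{y_0\}\times\prod\Pi_i$.

We pass to two variables in each block, as in \cite{Schmidt}. After renumbering, $\Pi_i$ is defined by $X_{i1}+\sum_{j\geq2}\beta_{ij}X_{ij}$ with $h(\beta_{i2})\geq h(\Pi_i)/n$. For each $X_{ij}$ with $j\geq3$ in turn, divide $\mathcal{G}$ by the highest possible power of $X_{ij}$ and then set $X_{ij}=0$. Restore the degrees by multiplying by powers of the $X_{i1}$. These operations do not increase the height or decrease the weighted order. Finally, homogenize in $y$ to a degree $e_0$ equal to a fixed multiple of $D$.

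We obtain a non-zero form on $\PP^{2r+m}\times(\PP^1)^m$. Its index at the point with components $y_0$ and $(-\beta_{i2}:1)$ is at least some $\vartheta\gg_m1$. Let $\Lambda$ be the constant that the product theorem attaches to this $\vartheta$. The conditions on the degrees hold if $C$ is large.

If \eqref{product} held with $i\geq1$, we would have $d_ih(\beta_{i2})\ll_mD$. But (ii) and \eqref{scale} give $d_ih(\beta_{i2})\gg\Theta\gg D\log B$, which rules this out for large $B$. So $y_0$ lies on a proper subvariety whose degree, height and degree of field of definition are all $O_m(1)$. There are only finitely many such subvarieties, by Northcott's theorem. Take $\Xi$ vanishing on all of them.
\end{proof}

\begin{lemma}\label{lem:near}
Consider $M$ distinct exceptional terms of the progression, of the same type, whose fields are pairwise linearly disjoint over $K$. If for some $\Theta$ they all satisfy $(1-\eps_1)\Theta\leq\log Q\leq\Theta$, then $M\ll_m1$.
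\end{lemma}

\begin{proof}[(Proof of Lemma \ref{lem:near})]
Take $d_1=\dots=d_m=1$ and $D$ as in \eqref{scale}. A single polynomial $G$ then serves for all $m$-tuples of the given terms, repetitions allowed. Let $\partial$ be a partial derivative in $(t,u)$ of least order such that
\[G^*=\sum_e(\partial G_e)(t_0,u_0,s_1,\dots,s_m;X_1,\dots,X_m)\,Y_1^{e_1}\cdots Y_m^{e_m}\]
is non-zero. Its order is at most $D$. By minimality and Leibniz's rule, substituting formal roots in $G^*$ gives the restriction of $\partial\widehat G$ to $(t,u)=(t_0,u_0)$.

We regard $G^*$ as an element of $\mathcal{W}^{\otimes m}$, where $\mathcal{W}$ is the space of polynomials $p(s,Y;X)$ over $\Kb$ that have degree at most $D'$ in $s$ and less than $g$ in $Y$, and are linear forms in $X$. Consider the $gM$ points of the curve $\Phi(t_0+su_0,Y)=0$ above the given values of $s$. The curve is \'etale over the $s$-line at these points. Each of them is an embedding of some $F_\tau$, and so carries a hyperplane. Let $\operatorname{ev}$ be the linear map on $\mathcal{W}$ which records, at each of these points, the Taylor coefficients of order at most $D/m$ of the restriction of $p$ to that hyperplane. Lemma \ref{lem:vanish} says that $\operatorname{ev}^{\otimes m}(G^*)=0$. A tensor power of an injective map is injective, so there is a non-zero $p=\sum_jp_jX_j$ in the kernel of $\operatorname{ev}$.

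Choose an irreducible component of the curve on which $p$ is not identically zero, and a point of this component above each of the $M$ values of $s$. The $M$ hyperplanes at these points are distinct: if two were equal, they would be defined over $K$ by linear disjointness, contrary to (i).

Suppose first that on this component $p$ is a function $p_0$ times a constant linear form. That form vanishes on at most one of the hyperplanes, so $p_0$ has $M-1$ zeros of order greater than $D/m$. Otherwise some Wronskian $p_jp_l'-p_lp_j'$ with respect to $s$ is non-zero. At each of the $M$ points, $p$ agrees with a function times a constant linear form, up to terms of order greater than $D/m$. So the Wronskian vanishes there to order at least $\lfloor D/m\rfloor$. In either case the function in question has degree $O(D')$, because the curve has bounded degree. Hence $(M-1)\lfloor D/m\rfloor\ll D'=Am^2D$, and the lemma follows since $D\geq m$.
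\end{proof}

\begin{proof}[(Proof of Proposition \ref{prop:gap})]
There are $\gg B^r(B^{1-\delta}/q)^r\gg B^{2r-1/8}$ pairs $(t_0,u_0)$ satisfying \eqref{pairs}. Call a pair \emph{good} if $t_0$ is admissible, the polynomial $\Xi(t_0,u_0,s_1,\dots,s_m)$ is non-zero, and for all $s\neq s'$ in $\{1,\dots,R\}$ the algebra
\[K[Y,Y']\big/\big(\Phi(t_0+su_0,Y),\ \Phi(t_0+s'u_0,Y')\big)\]
is a field. We estimate the proportion of pairs failing each condition.

If $\Delta$ is constant, every $t_0$ is admissible. Otherwise, after a unimodular change of variables, $t_1^{\deg\Delta}$ occurs in $\Delta$. Put $\eta_0=\delta/(5\deg\Delta)$ and fix $t_2,\dots,t_r$. If admissibility fails at $v$, then $t_1$ lies within $O(B^{1-\eta_0})$ of a root of $\Delta$ when $v$ is archimedean, and within $O(B^{-\eta_0})$ when $v$ is finite. So the first condition fails for a proportion $O(B^{-\eta_0})$.

The second condition fails only on a fixed hypersurface, hence for a proportion $O(B^{-7/8})$.

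For the third, the variety $\Phi(t,Y)=\Phi(t',Y')=0$ is irreducible, because $\Phi$ is absolutely irreducible. By Cohen's theorem \cite[\S\S3.2, 3.4]{Serre}, its fiber is the spectrum of a field for all but $O(B^{2r-1/2}\log B)$ integer points $(t,t')$ of norm at most $3B$. For $s\neq s'$, the map $(t_0,u_0)\mapsto(t_0+su_0,t_0+s'u_0)$ is injective. So the third condition fails for a proportion $O(R^2B^{-3/8}\log B)$.

Thus, if $\eta$ is small, the proportion of pairs that are not good is $o(B^{-\eta})$.

We claim that a good progression has at most $M_0=O_m(1)$ exceptional terms. It suffices to bound the number of each type. By Lemma \ref{lem:near}, boundedly many of them have $\log Q$ in any interval $[\Theta,2\Lambda\Theta]$. If there were too many in all, we could therefore find a chain of $m(\deg\Xi+1)$ terms along which $\log Q$ grows by a factor of at least $2\Lambda$ at each step. Cut the chain into $m$ consecutive blocks of length $\deg\Xi+1$. Since $\Xi(t_0,u_0,\cdot)$ is non-zero, we can choose $s_i^0$ from the $i$th block so that $\Xi(y_0)\neq0$. This contradicts Lemma \ref{lem:far}, and the claim follows.

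Any progression has at most $R$ exceptional terms. So the mean number of $s\leq R$ with $t_0+su_0$ exceptional, taken over all pairs \eqref{pairs}, is at most $M_0+o(RB^{-\eta})=o(RB^{-\eta})$. On the other hand, for each $s$ and $u_0$, every exceptional point equals $t_0+su_0$ for exactly one $t_0$ with $|t_0|\leq2B$. If there are $E$ exceptional points, the mean is therefore at least $RE/(5B)^r$. Hence $E=o(B^{r-\eta})$, as required.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Baker} M. Baker, \emph{A finiteness theorem for canonical heights attached to rational maps over function fields}, J. Reine Angew. Math. 626 (2009): 205--233.
\bibitem{Bombieri} E. Bombieri, \emph{On $G$-functions}, in Recent Progress in Analytic Number Theory, Vol. 2, Academic Press, 1981, 1--67.
\bibitem{Broberg} N. Broberg, \emph{A note on a paper by R. Heath-Brown: ``The density of rational points on curves and surfaces''}, J. Reine Angew. Math. 571 (2004): 159--178.
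\bibitem{CS} G. Call and J. Silverman, \emph{Canonical heights on varieties with morphisms}, Compositio Math. 89 (1993): 163--205.
\bibitem{CZ} P. Corvaja and U. Zannier, \emph{A subspace theorem approach to integral points on curves}, C. R. Math. Acad. Sci. Paris 334 (2002): 267--271.
\bibitem{ELV} J. Ellenberg, B. Lawrence and A. Venkatesh, \emph{Sparsity of integral points on moduli spaces of varieties}, arXiv:2109.01043.
\bibitem{Ev84} J.-H. Evertse, \emph{On equations in $S$-units and the Thue--Mahler equation}, Invent. Math. 75 (1984): 561--584.
\bibitem{Ev95} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995): 215--248.
\bibitem{EF} J.-H. Evertse and R. Ferretti, \emph{A further improvement of the Quantitative Subspace Theorem}, Ann. of Math. 177 (2013): 513--590.
\bibitem{Faltings} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991): 549--576.
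\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994): 109--138.
\bibitem{GH} J. Gunther and W. Hindes, \emph{Integral points of bounded degree on the projective line and in dynamical orbits}, arXiv:1607.08272.
\bibitem{Hindes} W. Hindes, \emph{The average number of integral points in orbits}, arXiv:1509.00752.
\bibitem{HS} L.-C. Hsia and J. Silverman, \emph{A quantitative estimate for quasi-integral points in orbits}, Pacific J. Math. 249 (2011): 321--342.
\bibitem{Ih1} S. Ih, \emph{Height uniformity for algebraic points on curves}, Compositio Math. 134 (2002): 35--57.
\bibitem{Ih2} S. Ih, \emph{Height uniformity for integral points on elliptic curves}, Trans. Amer. Math. Soc. 358 (2006): 1657--1675.
\bibitem{Pasten} H. Pasten, \emph{Power-saving bounds for Thue--Mahler and Mordell equations}, arXiv:2608.23559.
\bibitem{RV} M. Ru and P. Vojta, \emph{Schmidt's subspace theorem with moving targets}, Invent. Math. 127 (1997): 51--65.
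\bibitem{Schmidt} W. Schmidt, \emph{Diophantine Approximation}, Lecture Notes in Math. 785, Springer, 1980.
\bibitem{Serre} J.-P. Serre, \emph{Topics in Galois Theory}, Jones and Bartlett, 1992.
\bibitem{SilInt} J. Silverman, \emph{Integer points, Diophantine approximation, and iteration of rational maps}, Duke Math. J. 71 (1993): 793--829.
\bibitem{SilDyn} J. Silverman, \emph{The Arithmetic of Dynamical Systems}, Graduate Texts in Math. 241, Springer, 2007.
\bibitem{Steinmetz} N. Steinmetz, \emph{Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes}, J. Reine Angew. Math. 368 (1986): 134--141.
\bibitem{Vojta} P. Vojta, \emph{Roth's theorem with moving targets}, Amer. J. Math. 118 (1996): 989--996.
\bibitem{Yap} J. W. Yap, \emph{$S$-integral points in orbits on $\mathbb{P}^1$}, arXiv:2312.05094.
\end{thebibliography}
\end{document}
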